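\documentclass[12pt,oneside]{amsart}
\usepackage{amsmath,amssymb,fullpage,hyperref}

\theoremstyle{definition}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rmk}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\C}{{\mathbb C}}
\newcommand{\F}{{\mathbb F}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\Ql}{\overline{\mathbb Q}_{\ell}}
\newcommand{\Fp}{\overline{\mathbb F}_p}
\newcommand{\cB}{{\mathcal B}}
\newcommand{\cH}{{\mathcal H}}
\newcommand{\cL}{{\mathcal L}}
\newcommand{\cM}{{\mathcal M}}
\newcommand{\cO}{{\mathcal O}}
\newcommand{\bu}{{\mathbf u}}
\newcommand{\bphi}{{\boldsymbol\phi}}
\newcommand{\Rps}{R^{\mathrm{ps}}}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\IC}{IC}
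\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Frac}{Frac}
\DeclareMathOperator{\rad}{rad}

\begin{document}

\title{Algebraic entropy with coefficients in $\ell$-adic sheaves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $f$ be a self map of a smooth projective variety $X$ over $\Fp$, and let $\cL$ be a lisse $\ell$-adic sheaf ($\ell$ odd) with a morphism $f^*\cL\to\cL$. We bound the spectral radius on each $H^i(X,\cL)$ by the product of a spectral radius on the Gromov algebra of $f$ and the spectral radius on the stalks at periodic points. The sheaf need not be defined over a finite field. For finite $f$ we also bound the spectral radius on the total cohomology of every constructible complex. Over an arbitrary base field we deduce a purity theorem with coefficients for polarized self maps, and a product formula on the terms of a Leray spectral sequence.
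\end{abstract}

\maketitle

\section{Introduction}

Gromov \cite{Gro03} and Yomdin \cite{Yom87} computed the topological entropy of a surjective holomorphic self map of a compact K\"ahler manifold. It is the logarithm of the spectral radius on cohomology, and this spectral radius is already attained on classes of type $(p,p)$. The last assertion has algebraic analogues over any field.

Let $k$ be an algebraically closed field and $\ell$ a prime invertible in $k$. Absolute values and spectral radii $\rho(\cdot)$ are taken with respect to a fixed isomorphism $\tau\colon\Ql\to\C$. Let $f$ be a self map of a smooth projective variety $X$ of dimension $r$, with hyperplane class $H$. The \emph{numerical Gromov algebra} \cite[Definition 3.2]{Shu} is the smallest $f^*$-stable subalgebra containing $H$ in the ring of rational cycles modulo numerical equivalence. Let $\lambda_j$ be the spectral radius of $f^*$ on its part of codimension $j$, and put
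\[
\lambda^{Gr}=\max_j\lambda_j,\qquad \Lambda_i=\big(\lambda_{\lfloor i/2\rfloor}\lambda_{\lceil i/2\rceil}\big)^{1/2}\quad(0\le i\le 2r).
\]
After work of Esnault--Srinivas on surfaces \cite{ES13} and of Truong in all dimensions \cite{Tru16}, Shuddhodan proved the following.

\begin{thm}[{\cite[Theorem 1.5]{Shu}}]\label{Shu}
$\rho(f^*\mid H^*(X,\Ql))=\lambda^{Gr}$.
\end{thm}

His proof specializes to a finite field and estimates the intersection of the graph of $f^n$ with the K\"unneth projectors. Xie then separated the cohomological degrees, by composing $f$ with positive and negative powers of Frobenius (see also \cite{HT21}). In our notation his result reads as follows.

\begin{thm}[\cite{Xie24}]\label{Xie}
If $f$ is surjective, then $\rho(f^*\mid H^i(X,\Ql))\le\Lambda_i$, with equality for even $i$.
\end{thm}

For the Frobenius map, Theorem \ref{Xie} amounts to the Riemann hypothesis over finite fields. In that case there is a stronger theorem, which allows coefficients.

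\begin{thm}[{\cite[\S3.3]{Del80}}]\label{Deligne}
Let $X$ be defined over $\F_q$ and let $\cL$ be a lisse Weil sheaf, $\tau$-pure of weight $w$. Then the eigenvalues of Frobenius on $H^i(X,\cL)$ have absolute value $q^{(w+i)/2}$.
\end{thm}

In this article we introduce coefficients for an arbitrary self map. Let $K\in D^b_c(X,\Ql)$ and let $u\colon f^*K\to K$ be a morphism. It induces an endomorphism $\bu$ of $H^*(X,K)$, and it has iterates $u^{(n)}\colon f^{n*}K\to K$. If $z\in X(k)$ and $f^n(z)=z$, then $u^{(n)}$ induces an endomorphism $u^{(n)}_z$ of the stalk $\cH^*(K)_z$. Define the \emph{local spectral radius}
\[
\mu(u)=\sup\big\{\rho(u^{(n)}_z)^{1/n}\ :\ n\ge1,\ z\in X(k),\ f^n(z)=z\big\}.
\]
Bounds involving $\mu$ are asserted when it is finite. If $f$ is finite, $u$ induces a morphism $u^{ss}$ on the perverse semisimplification of $K$ (see \S\ref{devissage}). One has $\mu(u^{ss})=\mu(u)$ if $K$ is lisse, or is a direct sum of shifted simple perverse sheaves.

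\begin{thm}\label{main}
Let $k=\Fp$ and $\ell\ne2$.
\begin{enumerate}
\item Let $f$ be any self map, $\cL$ any lisse $\Ql$-sheaf on $X$, and $u\colon f^*\cL\to\cL$ any morphism. Then for every $i$,
\[
\rho(\bu\mid H^i(X,\cL))\le\mu(u)\,\Lambda_i.
\]
\item Let $f$ be finite, $K$ any object of $D^b_c(X,\Ql)$, and $u\colon f^*K\to K$ any morphism. Then
\[
\rho(\bu\mid H^*(X,K))\le\mu(u^{ss})\,\lambda^{Gr}.
\]
\end{enumerate}
Both assertions also hold for $\ell=2$ if each simple constituent of the coefficients is isomorphic to its pullback by some power of Frobenius.
\end{thm}

The coefficients need not come from a finite field, and in (2) they may have singular support and wild ramification. The next corollary shows that the factors $\lambda_j$ and $\lambda^{Gr}$ are optimal. Its case $\cL=\Ql$, which is allowed for every $\ell$, gives back the equalities in Theorems \ref{Shu} and \ref{Xie} by specialization.

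\begin{cor}\label{ext}
In Theorem \ref{main}~(1), suppose that $\cL\neq0$, that $u$ is an isomorphism, and that at each periodic point the eigenvalues of $u_z^{(n)}$ have a common absolute value. Then the spectral radius of the induced map on $\Ext^{2j}(\cL,\cL)$ is $\lambda_j$, and on the whole algebra $\Ext^*(\cL,\cL)$ it is $\lambda^{Gr}$.
\end{cor}

Over a general field there may be no periodic points. However, $(X,f,\cL,u)$ always admits a reduction to some $\Fp$ (Lemma \ref{reduction}), and one can use the periodic points of the reduction.

\begin{thm}\label{anyfield}
Let $k$ be any algebraically closed field, $\ell\neq2$, $\cL$ a lisse $\Ql$-sheaf on $X$, and $u\colon f^*\cL\to\cL$ a morphism.
\begin{enumerate}
\item For every reduction $(X_s,f_s,\cL_s,u_s)$ one has $\rho(\bu\mid H^i(X,\cL))\le\mu(u_s)\Lambda_i$.
\item Suppose that $f^*H$ is numerically equivalent to $aH$ with $a>1$. Then $\rho(\bu\mid H^i(X,\cL))\le\mu(u)a^{i/2}$. If all eigenvalues of all the $u_z^{(n)}$ have absolute value $a^{nw/2}$, then all eigenvalues of $\bu$ on $H^i(X,\cL)$ have absolute value $a^{(w+i)/2}$.
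\end{enumerate}
\end{thm}

Part (2) extends Theorem \ref{Deligne}, which we use in the proof, from Frobenius to all polarized self maps. Corollary \ref{leray} is an application to equivariant fibrations.

The proof of Theorem \ref{main} has two steps. When the coefficients carry a compatible Frobenius structure, we combine Xie's twisting by Frobenius with an estimate for each component of a fixed locus (Sections \ref{intersection} and \ref{pure}). General coefficients have no weights with which to separate the degrees. We therefore deform them inside the Zariski closure of their Frobenius orbit, show that no local or global eigenvalue changes, and move to an arithmetic point (Sections \ref{arithmetic} and \ref{general}). This use of arithmetic points goes back to de Jong \cite{dJ01}, Drinfeld \cite{Dri01} and Esnault--Kerz \cite{EK22}.

\section{Preliminaries from intersection theory}\label{intersection}

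We trivialize all Tate twists. Put
\[
\delta_j(f)=H^{r-j}\cdot f^*H^j,\qquad d_j=\limsup_n\delta_j(f^n)^{1/n},\qquad D_i=\big(d_{\lfloor i/2\rfloor}d_{\lceil i/2\rceil}\big)^{1/2}.
\]
The classes $f^{n*}H^j$ lie in the Gromov algebra, so $d_j\le\lambda_j$. We will prove all bounds with $d_j$ in place of $\lambda_j$. The advantage is that $d_j$ is visibly unchanged by specialization.

\subsection{Results that we use}
\begin{enumerate}
\item[(a)] For a fixed cycle class $\gamma$ of codimension $j$ on $X$, there is a constant $C$ with $|\gamma\cdot V|\le C\deg V$ for all effective $j$-cycles $V$ \cite[Proposition 2.9]{Shu}.
\item[(b)] For ample $\Q$-divisors $H,H'$, the sequence $\log(H^{r-j}\cdot H'^j)$ is concave. These are the Khovanskii--Teissier inequalities, valid in every characteristic \cite[\S1.6]{Laz04}.
\item[(c)] For a complex matrix $T$ one has $\rho(T)=\limsup_n|\Tr T^n|^{1/n}$.
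\end{enumerate}

\begin{lem}\label{concave}
For every self map $g$ of $X$, every $q>1$ and $0\le i\le2r$,
\[
\inf_{m\in\Z}\ \max_j\ q^{(j-i/2)m}\delta_j(g)\le q^r\big(\delta_{\lfloor i/2\rfloor}(g)\,\delta_{\lceil i/2\rceil}(g)\big)^{1/2}.
\]
\end{lem}

\begin{proof}
Replace $g^*H$ by the ample class $g^*H+\epsilon H$, which can only increase the $\delta_j$. By (b), the piecewise linear interpolation $h$ of $j\mapsto\log\delta_j$ is concave. A supporting line at $i/2$ gives a real number $t$ with $q^{(j-i/2)t}\delta_j\le e^{h(i/2)}$ for all $j$. Take an integer $m$ with $|m-t|\le1$, and then let $\epsilon\to0$.
\end{proof}

\subsection{An estimate for the components of a coincidence locus}
Let $a,b\colon X\to X$ be morphisms, and let $W\subset X$ be the inverse image of the diagonal $\Delta$ under $(a,b)$. The refined intersection with $\Delta$ is the class $\{c(a^*T_X)\cap s(W,X)\}_0$ of a zero cycle on $W$ \cite[\S6.1]{Ful98}. For a connected component $Z$ of $W$, let $i(Z)$ be the degree of the part supported on $Z$. For related estimates see \cite[Appendix B]{SV22}.

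\begin{prop}\label{components}
There is a constant $C$, depending only on $(X,H)$, such that
\[
\sum_Z|i(Z)|\le C\,(a^*H+b^*H)^r.
\]
\end{prop}

\begin{proof}
Choose $N\geq 1$ such that $\mathcal I_\Delta(N,N)$ is globally generated, and put $A=N(a^*H+b^*H)$. If $W=X$, then $i(X)=\deg(a)\deg c_r(T_X)$ and $\deg(a)\le A^r$. So assume $W\ne X$.

Let $E=\sum_ZE_Z$ be the exceptional divisor of the blow-up of $X$ along $W$. We omit pullbacks to the blow-up from the notation. Both $A$ and $B=A-E$ are globally generated, and by \cite[Corollary 4.2.2]{Ful98}
\begin{equation}\label{segre}
i(Z)=\sum_{e=1}^r a^*c_{r-e}(T_X)\cdot(B-A)^{e-1}\cdot E_Z.
\end{equation}

Let $\pi\colon P\to X$ be the flag bundle of $T_X$. The Chern roots of $T_X$ on $P$ are differences of ample classes. Hence each $c_j(T_X)$ is a $\Q$-linear combination of classes $\gamma=\pi_*(\xi_1\cdots\xi_s)$ with all $\xi_\nu$ ample. Such a class, pulled back to any projective variety $V\to X$, has nonnegative degree against a product of nef divisors. Indeed, this degree is an intersection number of nef divisors on $V\times_XP$.

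By (\ref{segre}), $i(Z)$ is therefore a fixed linear combination of the nonnegative numbers $a^*\gamma\cdot A^{e-1-t}B^t\cdot E_Z$, where $\gamma$ has codimension $r-e$ and $0\le t<e$. The sum of these numbers over $Z$ is $x_t-x_{t+1}$, where $x_t=a^*\gamma\cdot A^{e-t}B^t\ge0$. Thus $x_0\ge x_1\ge\dots\ge x_e\ge0$, and each sum is at most $x_0$. Finally $a_*(A^e)$ is effective, so (a) gives
\[
x_0=\gamma\cdot a_*(A^e)\le C'(a^*H)^{r-e}\cdot A^e\le C'A^r.\qedhere
\]
\end{proof}

The following form of the trace formula is standard (compare \cite[\S2.1]{AS07}).

\begin{lem}\label{trace}
Let $\cL$ be lisse and $v\colon a^*\cL\to b^*\cL$ a morphism. Choose a point $z$ in each connected component $Z$ of $W$. Then
\[
\sum_i(-1)^i\Tr(b_*\circ v\circ a^*\mid H^i(X,\cL))=\sum_Zi(Z)\Tr(v_z).
\]
\end{lem}

\begin{proof}
Let $\theta=\mathrm{id}_\cL\cup\mathrm{cl}(\Delta)\in H^{2r}_\Delta(X\times X,\cL\boxtimes\cL^\vee)$. Under the K\"unneth formula and Poincar\'e duality, $\theta$ corresponds to the identity of $H^*(X,\cL)$. So the left side is the degree of the class obtained from $(a,b)^*\theta$ by contracting with $v$. In $H^{2r}_W(X,\Ql)$, this class is the product of the locally constant function $\Tr(v|_W)$ with $(a,b)^*\mathrm{cl}(\Delta)$. The latter is the cycle class of the refined intersection.
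\end{proof}

\section{Coefficients with a Frobenius structure}\label{pure}

In Sections \ref{pure}--\ref{general} we take $k=\Fp$. Choose $\F_q$ over which $X$, $H$ and $f$ are defined; we enlarge $q$ when needed. The $q$-Frobenius $F\colon X\to X$ is a universal homeomorphism of degree $q^r$. It commutes with $f$, and $F^*H=qH$.

\begin{defn}\label{frob}
A \emph{Frobenius structure of weight zero} on $(K,u)$ is an isomorphism $\phi\colon F^*K\to K$ such that:
\begin{enumerate}
\item $u\circ f^*\phi=\phi\circ F^*u$;
\item whenever $F^Nz=z$, the eigenvalues of $\phi_z^{(N)}$ have absolute value at most $1$, and exactly $1$ if $K$ is a lisse sheaf;
\item the eigenvalues of the induced map $\bphi$ on $H^i(X,K)$ have absolute value $q^{i/2}$.
\end{enumerate}
\end{defn}

\begin{rmk}\label{weights}
Let $\cL$ be an irreducible lisse Weil sheaf on a smooth variety over $\F_q$. After a constant twist, its determinant has finite order and it is an \'etale sheaf \cite[1.3.4, 1.3.14]{Del80}. It is then pure of weight zero \cite[VII.7]{Laf02}, \cite[1.6]{Del12}, and its intermediate extension $\IC(\cL)$ is pure \cite[5.3.2]{BBD82}. Proper direct images preserve purity. So if $K$ is such a sheaf on $X$, or the intermediate extension of one on a smooth locally closed subvariety, then (2) and (3) hold after rescaling $\phi$.
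\end{rmk}

\begin{prop}\label{purecase}
Let $\ell\ne p$ be arbitrary, and suppose that $(K,u)$ has a Frobenius structure of weight zero. Then $\rho(\bu\mid H^*(X,K))\le\mu(u)\max_jd_j$. If $K$ is a lisse sheaf, then $\rho(\bu\mid H^i(X,K))\le\mu(u)D_i$ for every $i$.
\end{prop}

\begin{proof}
Write $\mu=\mu(u)$. We claim that there is a constant $C$ with
\begin{equation}\label{key}
\Big|\sum_i(-1)^i\Tr(\bu^n\bphi^m\mid H^i(X,K))\Big|\le C\mu^n\max_jq^{jm}\delta_j(f^n)
\end{equation}
for all $n\ge1$ and $m\ge1$, and for all $n\ge1$ and $m\in\Z$ if $K$ is a lisse sheaf.

Since $F$ is bijective on $X(k)$, all integer powers of $\phi$ act on the collection of stalks. Suppose $f^nF^mz=z$, and let $v_z$ be the endomorphism of the stalk at $z$ induced by $u^{(n)}$ and the $m$-th power of $\phi$. Choose $N\ge1$ with $F^Nz=z$. Then $f^{nN}z=z$, and $v_z^N$ is the product of the commuting operators $u_z^{(nN)}$ and $(\phi_z^{(N)})^m$. In the stated range of $m$ we obtain
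\begin{equation}\label{local}
\rho(v_z)\le\mu^n.
\end{equation}

Let $m\ge1$. The map $f^nF^m$ has zero differential. So its fixed points are isolated, they have $i(z)=1$, and the map is contracting near each of them. By \cite[Corollary 1.2.6, Theorem 2.1.3]{Var07}, the alternating sum in (\ref{key}) is the sum over these points of the alternating traces of $v_z$. By Proposition \ref{components}, the number of fixed points is at most a constant times
\[
(q^mf^{n*}H+H)^r=\sum_j\binom rjq^{jm}\delta_j(f^n).
\]
The stalks of $K$ have bounded dimension, so (\ref{key}) follows from (\ref{local}).

Now let $K$ be lisse and $m\le0$. Apply Lemma \ref{trace} with $a=f^n$, $b=F^{-m}$ and $v=(\phi^{(-m)})^{-1}\circ u^{(n)}$. On cohomology $v\circ a^*=b^*\bphi^m\bu^n$, so $b_*\circ v\circ a^*=q^{-rm}\bu^n\bphi^m$. Also
\[
(a^*H+b^*H)^r=q^{-rm}\sum_j\binom rjq^{jm}\delta_j(f^n).
\]
If $a(z')=b(z')=z$, then $f^nF^mz=z$ and the stalk of $v$ at $z'$ is $v_z$. So (\ref{key}) follows from Proposition \ref{components} and (\ref{local}), after cancelling $q^{-rm}$. This proves the claim.

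Let $\beta$ be an eigenvalue of $\bphi$ on $H^i(X,K)$. By Definition \ref{frob}~(3), its generalized eigenspace $H_\beta$ in $H^*(X,K)$ lies in degree $i$. The projector onto $H_\beta$ is a polynomial in $\bphi$. Taking the corresponding linear combination of (\ref{key}) for $m,m+1,\dots$ bounds $\Tr(\bu^n\bphi^m\mid H_\beta)$. This trace equals $\beta^m\Tr(\bu^n\mid H_\beta)$, because $\bu$ and $\bphi$ commute. Therefore
\[
|\Tr(\bu^n\mid H_\beta)|\le C'\mu^n\max_jq^{(j-i/2)m}\delta_j(f^n),
\]
with $C'$ independent of $n$ and $m$. For the first assertion take $m=1$ and apply (c). For the second, take the infimum over $m\in\Z$ for each $n$, and apply Lemma \ref{concave} and (c).
\end{proof}

\section{Arithmetic points of deformation spaces}\label{arithmetic}

\subsection{The deformation ring}
Let $U$ be a smooth connected variety over $k$, defined over $\F_q$, and let $x\in U(\F_q)$. Put $\Pi=\pi_1(U,x)$, and let $\varphi$ be the automorphism of $\Pi$ induced by Frobenius. Let $\cO$ be the ring of integers of a finite extension $E\subset\Ql$ of $\Q_\ell$. Fix a continuous representation $\bar\sigma$ of $\Pi$ of rank $n$ over the residue field of $\cO$, with $\bar\sigma\circ\varphi=\bar\sigma$.

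We use the following facts from \cite{Che14}; see \cite[\S4]{EK22}. The continuous determinants deforming that of $\bar\sigma$ are represented by a complete local Noetherian $\cO$-algebra $\Rps$. It is topologically generated by the coefficients of the characteristic polynomials of the elements of $\Pi$, and $\varphi$ acts on it. Over an algebraically closed field, every determinant comes from a unique semisimple representation.

A \emph{point} of a complete local Noetherian $\cO$-algebra with finite residue field will mean a continuous $\cO$-homomorphism to the ring of integers of a finite extension of $E$ in $\Ql$. If the algebra is a domain of characteristic zero, its points are Zariski dense. A point $y$ of $\Rps$ defines a semisimple lisse sheaf $\cL_y$ on $U$. We call $y$ \emph{arithmetic} if it is fixed by a positive power of $\varphi$.

\begin{thm}\label{density}
Let $\ell\ne2$, and let $R=\Rps/\mathfrak p$ for a $\varphi$-stable prime ideal $\mathfrak p$ not containing $\ell$. For every nonzero $g\in R$ there is an arithmetic point $y$ of $R$ with $y(g)\ne0$.
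\end{thm}

This is the Strong Conjecture of \cite{EK22} for odd $\ell$. We need it as a tool, and so include a proof. The restriction on $\ell$ comes from de Jong's conjecture \cite{dJ01}, established for $\ell\neq2$ by Gaitsgory \cite{Gai07}. It states that a continuous representation of the fundamental group of a normal variety over $\F_q$, over a local field of characteristic $\ell$, has finite image on the geometric fundamental group.

For $m\ge1$ let $I_m$ be the ideal generated by all $\varphi^m(b)-b$, in $\Rps$ or in $R$.

\begin{lem}\label{fixed}
For $\ell\neq2$ the ring $\Rps/I_m$ is finite over $\cO$, and $(\Rps/I_m)[1/\ell]$ is reduced.
\end{lem}

\begin{proof}
The first part follows de Jong's argument. If it fails, then $\Rps/(\ell,I_m)$ has positive dimension. So it has a continuous homomorphism with infinite image to $\F'[[t]]$, for some finite field $\F'$. This gives a semisimple representation $\bigoplus\sigma_a^{n_a}$ over an algebraic closure of $\F'((t))$, whose class is fixed by $\varphi^m$.

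Each $\sigma_a$ is continuous and defined over a local field. To see this, choose elements $e_{jk}$ of the group algebra which act as the matrix units in $\sigma_a$ and as zero in the other constituents. The characteristic polynomial of $e_{1j}\gamma e_{k1}$ is $(T-\sigma_a(\gamma)_{jk})^{n_a}T^{n-n_a}$. Its coefficients are continuous in $\gamma$ and lie in a fixed local field. So the same holds for a fixed $\ell$-power of $\sigma_a(\gamma)_{jk}$, and hence, in a finite extension, for $\sigma_a(\gamma)_{jk}$ itself.

For some $m'\geq 1$ we have $\sigma_a\circ\varphi^{m'}=B\sigma_aB^{-1}$, and after a finite extension we may assume $\det B=1$. The matrix $B$ normalizes the order spanned by $\sigma_a(\Pi)$, so it lies in a compact subgroup. Hence $\sigma_a$ extends continuously to the arithmetic fundamental group over $\F_{q^{m'}}$, and $\sigma_a(\Pi)$ is finite. All characteristic polynomials then have coefficients in $\F'$. This contradicts the infinitude of the image.

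For the second part we use weights on the group algebra, in the spirit of \cite{Lit21}. Consider an $\cO$-homomorphism $\Rps/I_m\to\Ql[\epsilon]$, where $\epsilon^2=0$, and let $T+\epsilon T'$ be the associated trace function. Traces determine characteristic polynomials in characteristic zero, so it suffices to show that $T'=0$. Put
\[
\cB=\Ql[\Pi]/\{c:\ T(cb)=T'(cb)=0\text{ for all }b\}.
\]
This algebra is finite dimensional, because the universal Cayley--Hamilton algebra is a finite $\Rps$-module \cite[Proposition 3.6]{WE18}. The forms $T(\,\cdot\,b)$ and $T'(\,\cdot\,b)$ span its dual, so left multiplication by $\Pi$ is continuous. The automorphism $\varphi^m$ of $\cB$ makes it the stalk at $x$ of a lisse Weil sheaf.

This sheaf is $\tau$-mixed by Remark \ref{weights}. By \cite[3.4.1]{Del80} it has an increasing weight filtration $W$ by lisse subsheaves, with geometrically semisimple graded pieces. The element $1$ is fixed by $\varphi^m$ and generates $\cB$, so $\cB=W_{\le0}$. The $\cB$-module $\cB/W_{<0}$ is semisimple, so $\rad\cB\subset W_{<0}$. Since $T'$ is $\varphi^m$-invariant, it vanishes on $W_{<0}$, and hence on $\rad\cB$.

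It also vanishes on commutators. For an idempotent $e\in\cB$, the pseudocharacter identity shows that $t=(T+\epsilon T')(e)$ satisfies $t(t-1)\cdots(t-n)=0$, so $T'(e)=0$. The radical, the commutators and the idempotents span $\cB$. Thus $T'=0$.
\end{proof}

\subsection{Proof of Theorem \ref{density}}
Suppose that $g$ vanishes at all arithmetic points of $R$. By Lemma \ref{fixed}, $g\in I_mR[1/\ell]$ for every $m$, and the only prime containing $(\ell,I_m)$ is the maximal ideal $\mathfrak m$. Hence
\begin{equation}\label{punctured}
g\in I_mR_{\mathfrak q}\quad\text{for every prime }\mathfrak q\ne\mathfrak m.
\end{equation}

Choose a subring $A=\cO[[t_1,\dots,t_d]]$ over which $R$ is finite, so that $\dim R=d+1$. Let $J_m\subset R$ be the ideal generated by the $d$ elements $\varphi^m(t_i)-t_i$. The extension of fraction fields is separable. Multiplying its diagonal idempotent by a suitable nonzero element of $A$, we obtain $\sum a_\nu\otimes b_\nu\in R\otimes_AR$ which annihilates every $1\otimes b-b\otimes1$ and satisfies $c:=\sum a_\nu b_\nu\ne0$.

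Put $c_m=\sum a_\nu\varphi^m(b_\nu)$. The rule $a\otimes b\mapsto a\varphi^m(b)$ defines a ring homomorphism $R\otimes_AR\to R/J_m$, so $c_mI_m\subset J_m$. By (\ref{punctured}), $gc_m\in J_mR_{\mathfrak q}$ for all $\mathfrak q\ne\mathfrak m$. We claim that for every point $y$ of $R$,
\begin{equation}\label{integral}
|y(gc_m)|_\ell\le\max_{b\in J_m}|y(b)|_\ell .
\end{equation}

This is a classical property of Rees valuations; here is the argument. If $J_m=0$, take $\mathfrak q=0$. Otherwise let $Y$ be the normalized blow-up of $J_m$, which is finite over $\mathbb P^{d-1}_R$. By the dimension formula, its closed fibre has codimension at least $(d+1)-(d-1)=2$. Off this fibre $gc_m$ is a section of the invertible ideal $J_m\cO_Y$, so by normality it is a section everywhere. Since $Y\to\Spec R$ is proper and surjective, $y$ lifts to a $\overline{\Z}_\ell$-point of $Y$. This proves (\ref{integral}).

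Now take $m=s!$ and let $s\to\infty$. Each $R/\mathfrak m^N$ is finite, so eventually $I_m\subset\mathfrak m^N$. Hence $c_m\to c$, and the right side of (\ref{integral}) tends to $0$. Thus $gc$ vanishes at every point of $R$, which is impossible since $gc\ne0$.\qed

\section{Gromov algebra and arbitrary coefficients}\label{general}

\subsection{Reduction to simple coefficients}\label{devissage}
Replacing $(f,u)$ by $(f^n,u^{(n)})$ raises $\rho(\bu)$ and $\mu(u)$ to the $n$-th power, and replaces $d_j$ by a number at most $d_j^n$. So we may pass to iterates when proving our bounds.

Let $f$ be finite, and view $u$ as a morphism $K\to f_*K$. The functor $f_*$ is exact for the perverse $t$-structure and preserves intermediate extensions. It also preserves semisimplicity, since induction from an open subgroup does so in characteristic zero. Hence $u$ acts on each perverse cohomology sheaf $P$ of $K$, and maps $\rad P$ into $f_*\rad P$. Here $\rad P$ is the smallest subobject with semisimple quotient.

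Let $K^{ss}$ be the sum of the graded pieces of the radical filtrations of the ${}^p\cH^i(K)$, shifted by $[-i]$, and let $u^{ss}$ be the induced morphism. By the long exact sequences, every eigenvalue on $H^*(X,K)$ occurs on $H^*(X,K^{ss})$. If $K$ is lisse, or a sum of shifted simple perverse sheaves, then the corresponding sequences of stalks are short exact, so $\mu(u^{ss})=\mu(u)$.

\begin{lem}\label{simple}
It suffices to prove the bounds of Theorem \ref{main}, with $d_j$ in place of $\lambda_j$, in the following two cases respectively.
\begin{enumerate}
\item[(I)] $K=\cL$ is lisse and irreducible, and $u\ne0$.
\item[(II)] $f$ is finite, $Y\subset X$ is a subvariety with $f(Y)=Y$, $K=\IC(\cL)$ for an irreducible lisse sheaf $\cL$ on a smooth dense open subset $U\subset Y$, and $u\ne0$.
\end{enumerate}
In both cases $\Hom(f^*K,K)$ is one dimensional.
\end{lem}

\begin{proof}
We start with the last assertion. A nonzero map $f^*\cL\to\cL$ is surjective, hence an isomorphism, so Schur's lemma applies. In case (II), $\Hom(K,f_*K)$ is the space of such maps at the generic point of $Y$.

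For part (1) of the theorem, use induction on the rank. We may assume that $u\neq0$ and that no proper nonzero lisse subsheaf is stable under an iterate of $u$. The image of $u$ is stable, so $u$ is an isomorphism. Then $\cM\mapsto u(f^*\cM)$ takes composition series to composition series. So $f^*$ permutes the classes of the irreducible constituents, and after an iteration it fixes them. Choose an irreducible $\cM\subset\cL$ and an isomorphism $w\colon f^*\cM\to\cM$. An eigenvector of $h\mapsto u\circ f^*h\circ w^{-1}$ on $\Hom(\cM,\cL)$ has stable image. Hence $\cL$ is irreducible.

For part (2), we may assume that $K$ is a semisimple perverse sheaf. Its subobjects are direct summands, so passing to a stable subobject or its quotient does not increase $\mu$. By induction on the length, assume that $u\ne0$ and that no proper nonzero subobject is stable under an iterate. Write $K=\bigoplus_a\IC(\cL_a)\otimes V_a$, where the $\IC(\cL_a)$ are distinct simple objects with supports $Y_a$.

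Draw an arrow $a\to b$ if $K\to f_*K$ has a nonzero component from the $a$-th summand to the direct image of the $b$-th. The resulting graph is strongly connected. An arrow $a\to b$ forces $f(Y_b)=Y_a$, and gives a surjection $f^*\cL_a\to\cL_b$ at the generic point of $Y_b$. So all ranks are equal, these surjections are isomorphisms, and $f$ permutes the finite set of supports. Therefore $b$ is determined by $a$, and the graph is a cycle. An iterate of $u$ preserves each summand, so there is only one. Then $u=u_a\otimes T$ with $T\in\mathrm{End}(V_a)$, and an eigenvector of $T$ shows that $\dim V_a=1$.
\end{proof}

\subsection{Moving to an arithmetic point}
We treat the two cases together, setting $U=Y=X$ in case (I).

\begin{prop}\label{replace}
Let $(K,u)$ be as in (I) or (II), with $\bu$ not nilpotent. Assume that $\ell\ne2$, or that $\cL$ is isomorphic to its pullback by a power of Frobenius. Then there is a pair $(K',u')$ of the same type, having a Frobenius structure of weight zero, such that
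\[
\mu(u')=\mu(u)\quad\text{and}\quad\rho(\bu'\mid H^i(X,K'))=\rho(\bu\mid H^i(X,K))\text{ for all }i.
\]
\end{prop}

\begin{proof}
After scaling $u$, there are $N\ge1$ and $i_0$ with $\Tr(\bu^N\mid H^{i_0}(X,K))=1$. Choose a finite extension $E$ of $\Q_\ell$ which contains the $N$-th roots of unity and over which $(\cL,u)$ is defined. After enlarging $q$, the setting of Section \ref{arithmetic} applies to $U$ and a residual representation of $\cL$.

\emph{Step 1: the orbit closure.} Let $y_m$ be the point of $\Rps$ defined by $F^{m*}\cL$, for $m\in\Z$. Among the Zariski closures of the orbits of $y_0$ under the positive powers of $\varphi$, choose a minimal one. It is irreducible, since a further power of $\varphi$ fixes each of its components. So after enlarging $q$, the ring $R=\Rps/\bigcap_m\ker y_m$ is a domain of characteristic zero.

Let $T\colon\Pi\to R$ be the trace, and let $\sigma$ be the associated representation over an algebraic closure of $\Frac R$. Since $\cL$ is irreducible, there are $\gamma_1,\dots,\gamma_{n^2}\in\Pi$ with $\Theta=\det(T(\gamma_i\gamma_j))\ne0$. The $\sigma(\gamma_i)$ form a basis of the matrix algebra. The coordinates of $\Theta\sigma(\gamma)$ in this basis lie in $R$ and are continuous in $\gamma$.

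Let $R'$ be the integral closure of $R$ in a finite extension of $\Frac R$ containing the entries of the $\sigma(\gamma_i)$. Let $M$ be the $R'$-span of $\sigma(\Pi)R'^n$. It is a finite $R'$-module of generic rank $n$. The action of $\Pi$ on $M$ is continuous, since multiplication by $\Theta$ is a homeomorphism of $M$ onto its image. We regard $M$ as a lisse sheaf on $U$.

On $U\cap f^{-1}U$ we have $f^*F^{m*}\cL\simeq F^{m*}\cL$ for all $m$. So $f^*M$ and $M$ have the same character there, and over $\Frac R'$ the latter is absolutely irreducible. They are therefore isomorphic over $\Frac R'$.

\emph{Step 2: interpolation.} For a point $y$ of $R'$, put $K_y=\cL_y$ in case (I) and $K_y=\IC(\cL_y)$ in case (II). We claim that there is a nonzero $g\in R'$ with the following property. For every point $y$ with $y(g)\neq0$, the sheaf $\cL_y$ is irreducible and there is a nonzero $u_y\colon f^*K_y\to K_y$, such that each of the polynomials
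\begin{equation}\label{polys}
\det(t-\bu_y\mid H^i(X,K_y)),\qquad\det(t-(u_y)^{(\nu)}_z\mid\cH^i(K_y)_z)\quad(f^\nu z=z)
\end{equation}
is the image under $y$ of a polynomial over $R'[1/g]$ that does not depend on $y$.

Choose a power series ring $A$ over $\cO$ over which $R'$ is a finite extension. We work in $D^b_c(-,A)$ \cite{Eke90}, \cite[Appendix A]{GL96}. As $A$ is regular, this category has truncation functors and the six operations, and the latter commute with derived specialization at points of $A$. In case (I) put $K_M=M$. In case (II), let $e=\dim Y$ and use Deligne's formula \cite[2.1.11]{BBD82}:
\[
K_M=\tau_{\le-1}Rj_{e*}\cdots\tau_{\le-e}Rj_{1*}M[e].
\]
Here $j_s\colon U_{s-1}\to U_s$ are open immersions with $U_0=U$ and $U_e=Y$. They are chosen successively so that $U_s\setminus U_{s-1}$ is smooth of pure dimension $e-s$ (or empty), and the cohomology sheaves of the $s$-th direct image are lisse on it. The ring $R'$ acts on all these complexes by functoriality.

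After tensoring with $\Frac A$, Step 1 gives an $R'$-linear morphism $f^*K_M\to K_M$. In case (II) this is because $K_M$ and $f_*K_M$ are then intermediate extensions, so a morphism at the generic point extends uniquely. Multiplying by a nonzero element of $A$ gives an $R'$-linear morphism $u_M$ in $D^b_c(Y,A)$.

By constructibility, the stalks of the cohomology sheaves of the finitely many complexes above, together with the $H^i(Y,K_M)$, give only finitely many isomorphism classes of finite $R'$-modules. Choose a nonzero $g\in A$ such that:
\begin{itemize}
\item all these modules become free over $R'[1/g]$;
\item $R'[1/g]$ is \'etale over $A[1/g]$;
\item $\Theta$, and the stalk of $u_M$ at the generic point of $Y$, become invertible over $R'[1/g]$.
\end{itemize}
At a point of $A$ where $g$ does not vanish, the higher Tor groups of these modules with $\Ql$ are zero. So specialization commutes with the truncations, with cohomology of stalks and with global cohomology. The specialization of $K_M$ is thus the sum of the $K_y$ over the points $y$ above the given one. Let $u_y$ be the morphism induced by $u_M$. The characteristic polynomials of $u_M$ and its iterates on the free $R'[1/g]$-modules interpolate (\ref{polys}), which proves the claim.

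\emph{Step 3: the polynomials are constant.} Let $S$ be the set of points $y$ of $R'$ which lie over some $y_m$ and satisfy $y(g)\neq0$. It is Zariski dense. For $y\in S$ over $y_m$, Lemma \ref{simple} gives $(K_y,u_y)\simeq(F^{m*}K,c_yF^{m*}u)$ for a nonzero scalar $c_y$. The morphism $F^{m*}u$ has the same characteristic polynomials on cohomology as $u$. At a periodic point $z$ it has those of $u$ at $F^mz$.

The function $y\mapsto\Tr(\bu_y^N\mid H^{i_0}(X,K_y))$ is given by an element of $R'[1/g]$, which is nonzero since it takes the value $c_y^N$ on $S$. Adjoin an $N$-th root of it to $\Frac R'$, enlarge $R'$ and $g$ so that this root is a unit of $R'[1/g]$, and divide $u_y$ by its value. Then
\begin{equation}\label{normal}
\Tr(\bu_y^N\mid H^{i_0}(X,K_y))=1\quad\text{whenever }y(g)\ne0.
\end{equation}

Now $c_y^N=1$ for $y\in S$. Moreover each $z\in X(k)$ has a finite Frobenius orbit. So each coefficient of each polynomial (\ref{polys}) takes finitely many values on $S$, all in $E$. Since $S$ is dense and $R'$ is a domain, every such coefficient is a constant in $E$. Comparing with one point of $S$, we find that \emph{every} point $y$ with $y(g)\ne0$ satisfies $\mu(u_y)=\mu(u)$ and has the same spectral radii on cohomology as $u$.

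\emph{Step 4: the Frobenius structure.} Apply Theorem \ref{density} to a nonzero element of $gR'\cap R$. It gives a point $y$ of $R'$ with $y(g)\ne0$ which lies over an arithmetic point. If $y_0$ is already arithmetic, then $R=\cO$ and that theorem is not needed.

After enlarging $q$, there is an isomorphism $\phi\colon F^*K_y\to K_y$. By Lemma \ref{simple}, $u_y\circ f^*\phi=\zeta\,\phi\circ F^*u_y$ for a scalar $\zeta$. So $\bu_y$ is conjugate to $\zeta\bu_y$, and (\ref{normal}) gives $\zeta^N=1$. Replacing $(F,\phi)$ by its $N$-th iterate gives Definition \ref{frob}~(1). By Remark \ref{weights} the other two conditions hold after rescaling $\phi$. Take $(K',u')=(K_y,u_y)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
By Lemma \ref{simple} we are in case (I) or (II), and we may assume that $\bu$ is not nilpotent. Apply Proposition \ref{purecase} to the pair given by Proposition \ref{replace}. This proves the bounds with $d_j$ in place of $\lambda_j$, and $d_j\le\lambda_j$.
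\end{proof}

\begin{proof}[Proof of Corollary \ref{ext}]
We have $\Ext^i(\cL,\cL)=H^i(X,\cL\otimes\cL^\vee)$, and the morphism induced on $\cL\otimes\cL^\vee$ has local spectral radius $1$. This gives the upper bounds. The constant sheaf is an equivariant direct summand of $\cL\otimes\cL^\vee$. The codimension $j$ part of the Gromov algebra, tensored with $\Ql$, is a subquotient of $H^{2j}(X,\Ql)$. This gives the lower bounds.
\end{proof}

\section{Arbitrary base fields}

Now let $k$ be any algebraically closed field. A \emph{reduction} of $(X,f,\cL,u)$ is the closed fibre of a smooth projective model of these data, and of $H$, over a strictly henselian Noetherian local subring $S\subset k$ with residue field $\Fp$, $p\ne\ell$. By smooth and proper base change, it has the same cohomology, the same $\bu$ and the same numbers $\delta_j(f^n)$.

\begin{lem}\label{reduction}
Reductions exist. If $f^*H$ is numerically equivalent to $aH$ with $a>1$, then every characteristic polynomial of $u_s^{(n)}$ at a fixed point of $f_s^n$ is that of $u^{(n)}$ at a fixed point of $f^n$ in $X(k)$.
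\end{lem}

\begin{proof}
Choose a connected finite \'etale Galois cover $X'\to X$ on which $\cL$ has pro-$\ell$ monodromy. Spread out $X$, $X'$, $f$ and $H$ over a normal finitely generated subring of $k$ containing $1/\ell$, with smooth projective geometrically connected fibres. Let $S\subset k$ be its strict henselization at a closed point.

The map $\pi_1(X)\to\pi_1(X_S)$ is surjective, and the corresponding map for $X'$ is bijective on maximal pro-$\ell$ quotients \cite[Expos\'e X]{SGA1}. The second fact shows that $\cL$ extends to $X_S$, and the first that $u$ extends.

In the polarized case, $f^n$ fixes no curve pointwise in any fibre, since the degree of such a curve would be $a^n$ times itself. So the fixed scheme of $f^n$ in $X_S$ is finite over $S$. It is locally cut out by $r$ equations, hence flat. Each of its connected components therefore has a $k$-point. The characteristic polynomial of $u^{(n)}$ is constant on each component.
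\end{proof}

\begin{proof}[Proof of Theorem \ref{anyfield}]
Part (1) is Theorem \ref{main}~(1) for the reduction, in the form with the $d_j$. In (2) we have $\Lambda_i=a^{i/2}$, and $\mu(u_s)\le\mu(u)$ by Lemma \ref{reduction}. This gives the inequality.

Assume the hypothesis on the eigenvalues. A reduction has periodic points, so $X$ has one as well. Thus $u$ is invertible at one stalk, and hence everywhere. Its inverse transpose on $\cL^\vee$ has local spectral radius $a^{-w/2}$. By Poincar\'e duality, if $\alpha$ is an eigenvalue on $H^i(X,\cL)$, then $a^r/\alpha$ is an eigenvalue on $H^{2r-i}(X,\cL^\vee)$. The inequalities for $\cL$ and $\cL^\vee$ together give $|\alpha|=a^{(w+i)/2}$.
\end{proof}

We finish with a statement about constant coefficients. It refines the product formula for dynamical degrees \cite{DN11} to the individual terms of a Leray spectral sequence. Let $\pi\colon Y\to X$ be smooth and projective with connected fibres of dimension $e$. Let $g$ be a self map of $Y$ with $\pi g=f\pi$, and let $L$ be a very ample class on $Y$. For any closed fibre $Y_x$ put
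\[
\nu_b=\limsup_n\big(g^{n*}L^b\cdot L^{e-b}\cdot[Y_x]\big)^{1/n}.
\]

\begin{cor}\label{leray}
For every $k$ and every $\ell$ invertible in $k$,
\[
\rho\big(g^*\mid H^i(X,R^b\pi_*\Ql)\big)\le\Lambda_i\big(\nu_{\lfloor b/2\rfloor}\nu_{\lceil b/2\rceil}\big)^{1/2},
\]
with equality when $i$ and $b$ are even.
\end{cor}

\begin{proof}
By specialization and Proposition \ref{purecase}, $\lambda_j\le\rho(f^*\mid H^{2j}(X,\Ql))\le d_j\le\lambda_j$. So both sides of the assertion are unchanged by specialization, and we may assume that everything is defined over a finite field. Then $\cL=R^b\pi_*\Ql$ is pure, and its Frobenius structure commutes with the morphism $u$ induced by $g$.

If $f^nz=z$, then $u_z^{(n)}$ is the pullback by $g^n|_{Y_z}$. Proposition \ref{purecase} for the constant sheaf on $Y_z$ gives $\mu(u)\le(\nu_{\lfloor b/2\rfloor}\nu_{\lceil b/2\rceil})^{1/2}$. The same proposition on $X$ gives the inequality.

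The sheaf $\cL$ is semisimple \cite[3.4.1]{Del80}, so $H^i(X,\Ql)\otimes H^0(X,\cL)$ embeds equivariantly in $H^i(X,\cL)$. For even $b$, the space $H^0(X,\cL)$ contains the images of the classes $g^{n*}L^{b/2}$, so the spectral radius on it is at least $\nu_{b/2}$. For even $i$, the spectral radius on $H^i(X,\Ql)$ is $\Lambda_i$. This gives the equality.
\end{proof}

Some natural questions are not settled here. We do not know whether $\mu(u^{ss})$ can always be replaced by $\mu(u)$ in Theorem \ref{main}~(2), or whether ramified sheaves satisfy a bound in each degree as in (1). Nor do we know whether, for irreducible lisse $\cL$, the numbers $|\alpha|^{1/n}$ agree for all eigenvalues $\alpha$ of all the $u_z^{(n)}$. For Frobenius this is Lafforgue's purity theorem. In general it would show that $\mu(u)$ is always finite for lisse sheaves, and can be computed at a single periodic point.

\end{document}
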